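\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\mom}[1]{\left[\!\left[#1\right]\!\right]_q}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ad}{Ad}
\allowdisplaybreaks

\title{Two-dimensional quantum chromodynamics\\ through the Yang--Mills flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct Euclidean quantum chromodynamics on the two-dimensional torus, for every compact simply connected gauge group, every coupling constant, and any number of quarks of arbitrary masses, zero included. The quark determinant, multiplied by an explicit power of the ultraviolet cutoff, converges almost surely and in every $L^q$, $q<\infty$, of the Yang--Mills measure.

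As a consequence, the cutoff theories converge in total variation, and the meson correlation functions of massive quarks converge as well. The proof expresses the quark action through the dissipation of the Yang--Mills flow and controls small Dirac eigenvalues by a Schur complement. Both steps have analogues in the approach of Luo, Sun and Wang to the Toda system.

\medskip
\noindent\emph{Keywords:} Yang--Mills flow, fermion determinant, Yang--Mills measure, continuum limit.

\noindent\emph{2020 MSC:} 81T08, 81T13, 58J35, 58J52.
\end{abstract}

\section{Introduction}

Quantum chromodynamics in two dimensions (QCD$_2$) is the simplest quantum field theory in which a non-abelian gauge field interacts with fermions. Let $\T=\mathbb R^2/\mathbb Z^2$. Let $G\neq\{1\}$ be a compact, connected and simply connected Lie group, with a unitary representation on $\mathbb C^N$ that embeds its Lie algebra $\mathfrak g$ in $\mathfrak u(N)$. The main example is $\mathrm{SU}(N)$. We put $\abs{X}^2=-\tr X^2$ on $\mathfrak g$. For a $\mathfrak g$-valued one-form $A=A_1dx+A_2dy$, set
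\[
\nabla_j=\partial_j+A_j,\qquad F_A=[\nabla_1,\nabla_2],\qquad T_A=\nabla_1+i\nabla_2,\qquad
\slashed D_A=\begin{pmatrix}0&-T_A^*\\ T_A&0\end{pmatrix}.
\]
These operators act on functions that are antiperiodic in both variables. Integrating out a quark of mass $m\ge0$ produces the determinant of $\slashed D_A+m$. For smooth $A$ it is defined by zeta regularization:
\[
D_m(A)={\det}_\zeta\,(T_A^*T_A+m^2),
\]
with the value zero if there is a kernel. QCD$_2$ with squared coupling $\tau>0$ and quark masses $m_1,\dots,m_f\geq0$, $f\geq1$, is the formal probability measure
\begin{equation}\label{eq:formal}
d\nu(A)=\frac1Z\prod_{j=1}^fD_{m_j}(A)\,\exp\Big(-\frac1{2\tau}\int_\T\abs{F_A}^2\Big)\,dA .
\end{equation}
By scaling, this covers square tori of every size.

In physics, the model has been a testing ground for confinement and for the meson spectrum since the work of 't~Hooft \cite{tH74}. The massless determinant was expressed as a Wess--Zumino--Witten action by Polyakov and Wiegmann \cite{PW}.

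In geometry, $-\ln D_0$ is Donaldson's functional \cite{Qui,Don}. Suppose $T_A=e^{-\theta}T_0e^{\theta}$ with $\theta$ real, diagonal and traceless. Then, up to a constant, $-\ln D_0$ equals $\frac1{2\pi}\sum a^{ij}\int\langle du_i,du_j\rangle$, where $u_i=\theta_i-\theta_{i+1}$ and $(a^{ij})$ is the inverse Cartan matrix. This is a multiple of the Dirichlet part of the Toda functional. For line bundles, upper bounds on such determinants are inequalities of Moser--Trudinger type \cite{GS,Ber}.

The analytic difficulty in \eqref{eq:formal} is that a typical field is a distribution, on which the quark action is infinite. Once the divergent constant is subtracted, the action is no longer bounded below. Its exponential must then be integrated against a measure that is not Gaussian.

\subsection{Motivations}

Without quarks, \eqref{eq:formal} is the Yang--Mills measure. It was constructed as a random holonomy field by Driver \cite{Dri}, Sengupta \cite{Sen} and L\'evy \cite{Lev}, among others. Chevyrev \cite{Che} realized it on the torus as a random distribution. Chevyrev and Shen \cite{CS} decomposed it, in a suitable gauge, into a Gaussian free field and an almost Lipschitz remainder.

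With matter fields, the classical constructions concern the group $\mathrm U(1)$. Two-dimensional electrodynamics was constructed by Fr\"ohlich and Seiler \cite{FS} through bosonization, and by Weingarten and Challifour \cite{WC} from the lattice. The abelian Higgs model is due to Brydges, Fr\"ohlich and Seiler \cite{BFS}. In these works the gauge field is Gaussian before it is coupled to matter.

For non-abelian groups, lattice determinants still satisfy a diamagnetic upper bound \cite{BFS,Sei}, and there is a Hamiltonian formulation on a circle \cite{LS}. Klimek and Kondracki \cite{KK} sketched a construction of the measure for $\mathrm{SU}(2)$. To our knowledge, no complete construction of \eqref{eq:formal} has been given for a non-abelian group, in any volume. We give one here.

\subsection{Main results}

Let $\Lambda_n$, $n\ge0$, be the square grid on $\T$ of mesh $\epsilon_n=2^{-n}$, and let $\tau_n=\tau\epsilon_n^2$. Let $H_t$ be the kernel of $e^{t\Delta_G/2}$ with respect to normalized Haar measure. The probability measures
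\[
d\mu_n(U)\ \propto\ \prod_{\text{plaquettes }p}H_{\tau_n}(U_{\partial p})\prod_{\text{edges }e}dU_e
\]
are consistent under multiplication of the two halves of each edge. Their projective limit $\mu$ is the Yang--Mills measure \cite{Dri,Sen,Lev}. We write $(U^n)_{n\ge0}$ for a sample of $\mu$.

Almost every lattice field $U$ has a canonical \emph{interpolation}. This is a bounded connection with holonomies $U$, whose curvature on each plaquette $p$ is covariantly constant and conjugate to $\epsilon_n^{-2}\log U_{\partial p}$. It is unique up to gauge (Lemma \ref{lem:interp}). Moreover, $D_m$ extends by continuity to a gauge invariant function of bounded connections (Lemma \ref{lem:formula}). We write $D_m(U)$ for its value at the interpolation of $U$. Cutting off the gauge field while keeping the fermions in the continuum is a familiar device in physics, see \cite{tH95}.

\begin{theorem}\label{thm:det}
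Let $\sigma=\tau\dim G/(4\pi^2)$. For every $m\geq0$ the limit
\[
\mathcal D_m=\lim_{n\to\infty}\epsilon_n^{-\sigma}D_m(U^n)
\]
exists $\mu$-almost surely and in $L^q(\mu)$ for every $q<\infty$. If $m>0$, then $\mathcal D_m>0$ almost surely.
\end{theorem}

A \emph{quark loop} is a gauge invariant function of the form
\begin{equation}\label{eq:loop}
L(A)=\Tr\big(\phi_1(\slashed D_A+m_1')^{-1}\cdots\phi_r(\slashed D_A+m'_r)^{-1}\big),\qquad r\geq2,\quad m_j'>0 .
\end{equation}
Here the $\phi_j$ are smooth $2\times2$ matrix functions acting on the spinor index, with disjoint supports if $r=2$. By Wick's rule, the correlation functions of flavor-changing meson fields at separated points are expectations of polynomials in quark loops. Our main result is the following.

\begin{theorem}\label{thm:main}
For all $\tau>0$ and $m_1,\dots,m_f\geq0$, the probability measures
\[
d\nu_n=Z_n^{-1}\prod_{j=1}^fD_{m_j}(U^n)\,d\mu
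\]
converge in total variation to the probability measure $d\nu=Z^{-1}\prod_j\mathcal D_{m_j}\,d\mu$, where $0<Z<\infty$. We have $\nu\neq\mu$. The $\nu_n$-expectation of every polynomial in dyadic Wilson loops and quark loops, evaluated at the interpolation of $U^n$, has a finite limit.
\end{theorem}

The flow time can also serve as the cutoff, and it gives the same determinant.

\begin{theorem}\label{thm:flow}
In suitable gauges the interpolations of $U^n$ converge almost surely to a distribution $A$, from which the Yang--Mills--DeTurck flow $A(t)$ exists for a positive time. There is a constant $c>0$ such that, for every $m\geq0$,
\[
t^{-\sigma/2}D_m(A(t))\longrightarrow c\,\mathcal D_m\qquad\text{in probability as }t\searrow0 .
\]
\end{theorem}

\begin{rem}
The measure $\nu$ inherits gauge invariance and invariance under dyadic translations from the $\nu_n$. These results remove the ultraviolet cutoff in finite volume. We do not treat the infinite volume limit, reflection positivity, or regularizations that also put the fermions on a lattice.
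\end{rem}

\subsection{Strategy of the proof of Theorem \ref{thm:main}}

Two steps of the proof have analogues in the work of Luo, Sun and Wang \cite{LSW} on the Toda system. They run a gradient flow, so that the drop of their functional becomes a dissipation integral. Their key observation is that a Schur complement, combined with the sharp inequality for a system of a different rank, bounds the remaining block uniformly \cite[Section 6]{LSW}. Like them, we use a gradient flow, and a Schur complement also enters our estimate of the quark action. Our functional and our flow differ from theirs, so we use none of their theorems.

The gradient flow of $-\ln D_0$ on a complex gauge orbit is the Yang--Mills flow \cite{Don}, and along it
\[
\frac{d}{dt}\ln D_0(A(t))=\frac1\pi\norm{F_{A(t)}}^2
\]
(Lemma \ref{lem:mono}). For large times this bounds $D_0$ in terms of the rank alone. We apply that bound to a system of higher rank, whose Schur complement consists of the lowest modes of $T_A^{-1}$. This controls the determinant with those modes removed (Theorem \ref{thm:partial}), and then the massive determinant (Lemma \ref{lem:massive}).

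For small times the same formula shows that the only divergent part of the action is $\frac1{2\pi}\norm{PA}^2$, where $PA$ is the coexact part of $A$ (Lemma \ref{lem:formula}). We choose a gauge in which the interpolations are almost a martingale, and renormalize this term (Theorem \ref{thm:decay}). Nelson's argument \cite{Nel} then gives integrability.

Gauge fixing scale by scale was used by Chevyrev \cite{Che}. For the flow as a smoothing of random gauge fields, see \cite{Lus,CC,CCHS}. Auxiliary bundles were used to estimate Dirac eigenvalues by Vafa and Witten \cite{VW}.

\subsection{Notations}

We write $\norm{\cdot}$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\T)$. We let $P$ be the orthogonal projection onto coexact one-forms, and put $P_t=Pe^{t\Delta}$. We fix $\kappa=1/20$ and set
\[
\norm{A}_*=\sup_{0<s\le1}s^\kappa\norm{e^{s\Delta}A}_\infty .
\]
This is the norm of the Besov space $B^{-1/10}_{\infty,\infty}$. Since $\norm{e^{s\Delta}A}_\infty\le\min(\norm A_\infty,Cs^{-3/2}\norm A_{H^{-2}})$, we have
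\begin{equation}\label{eq:interp}
\norm A_*\le C\norm A_\infty^{29/30}\norm A_{H^{-2}}^{1/30}.
\end{equation}
Gauge transformations act by $g\cdot A=\Ad_gA-dg\,g^{-1}$. The holonomy along a path $\gamma$ solves $\dot y=yA(\dot\gamma)$, so a link variable from $x$ to $x'$ transforms as $g(x)Ug(x')^{-1}$. The loop $\partial p$ runs counterclockwise from the lower left corner $x_p$ of $p$. For $u\in G$, $\log u$ is the shortest logarithm. It is unique off a null set, on which we make a measurable choice. Constants may depend on $G$, its representation, $\tau$ and the masses.

\section{A priori estimates}

In this section and the next, $E$ is any Hermitian vector bundle over $\T$ with a smooth unitary connection, and $T=\nabla_1+i\nabla_2$. This includes antiperiodic functions, which are sections of a flat bundle. Adding a bundle endomorphism to $T$ gives the operator of another unitary connection. With $B=iF$ we have
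\[
\Box^+:=T^*T=\nabla^*\nabla-B,\qquad \Box^-:=TT^*=\nabla^*\nabla+B,
\]
and the index of $T$ is $\deg E=\frac1{2\pi}\int\tr B$. We use the heat kernel expansion \cite[Chapter 2]{BGV}
\begin{equation}\label{eq:heat}
e^{-s\Box^\pm}(x,x)=\frac1{4\pi s}\pm\frac{B(x)}{4\pi}+O(s).
\end{equation}
It is uniform on $C^\infty$-bounded sets of connections, and may be differentiated in $s$ and in parameters.

Let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $\Box^+$. Put $\Theta_k(s)=\sum_{j>k}e^{-s\lambda_j}$, and let $D^{(k)}$ be the zeta regularized product of the $\lambda_j$ with $j>k$. With $a_0=\rk E/4\pi$, $a_1=\frac12\deg E-k$ and Euler's constant $\gamma_E$,
\[
\ln D^{(k)}=a_0-\gamma_Ea_1-\int_0^1\Big(\Theta_k(s)-\frac{a_0}s-a_1\Big)\frac{ds}s-\int_1^\infty\Theta_k(s)\frac{ds}s .
\]
Hence $D^{(k)}\in[0,\infty)$ is continuous under smooth convergence of connections. The same holds for $D_m$. Also $D_0=\lambda_1\cdots\lambda_kD^{(k)}$.

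The next formula is the classical chiral anomaly. For $m>0$ we put $R^\pm=(\Box^\pm+m^2)^{-1}$.

\begin{lem}[Variation formula]\label{lem:var}
Suppose $\dot T=[T,\theta]$, where $\theta$ is a smooth Hermitian endomorphism. For $m>0$,
\[
\frac d{dt}\ln D_m=\frac1\pi\int_\T\tr(\theta B)-4m^2\Tr(\theta R^+BR^-).
\]
If $T$ is invertible, this holds for $m=0$ without the last term.
\end{lem}

\begin{proof}
We have $\dot\Box^+=\theta\Box^++\Box^+\theta-2T^*\theta T$. Since $Te^{-s\Box^+}T^*=\Box^-e^{-s\Box^-}$, it follows that
\[
\frac d{dt}\Tr e^{-s\Box^+}=2s\,\varphi'(s),\qquad \varphi(s)=\Tr\theta\big(e^{-s\Box^+}-e^{-s\Box^-}\big).
\]
By \eqref{eq:heat}, $\varphi(0)=\frac1{2\pi}\int\tr(\theta B)$ and $\varphi'$ is bounded near $0$. Therefore
\[
\frac d{dt}\ln D_m=-2\int_0^\infty e^{-sm^2}\varphi'(s)\,ds .
\]
For $m=0$ and invertible $T$ this is $2\varphi(0)$. For $m>0$ it is $2\varphi(0)-2m^2\Tr\theta(R^+-R^-)$, and $R^+-R^-=2R^+BR^-$.
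\end{proof}

The Yang--Mills flow is $\partial_tA=-d_A^*F_A$. Its DeTurck version is
\begin{equation}\label{eq:flow}
\partial_tA=-d_A^*F_A-d_Ad^*A=\Delta A+A*\partial A+A*A*A,
\end{equation}
where $*$ denotes multilinear expressions with constant coefficients. Put $K_m(A)=4m^2\Tr(BR^+BR^-)$ for $m>0$, and $K_0=0$.

\begin{lem}[Monotonicity formula]\label{lem:mono}
Along a smooth solution of either flow,
\[
D_m(A(0))=D_m(A(t))\exp\int_0^t\Big(-\frac1\pi\norm{F_{A(s)}}^2+K_m(A(s))\Big)ds .
\]
In particular $D_0(A(t))$ is nondecreasing.
\end{lem}

\begin{proof}
The Yang--Mills flow reads $\dot A_1=-[\nabla_2,F]$, $\dot A_2=[\nabla_1,F]$, that is, $\dot T=[T,B]$. Apply Lemma \ref{lem:var} with $\theta=B$. The extra term in \eqref{eq:flow} is an infinitesimal unitary gauge transformation, which does not change the spectrum. Along both flows the operators $T$ are conjugate to each other. So if $m=0$ and $T$ has a kernel, both sides vanish. We use the case $m=0$ only in degree zero, where an injective $T$ is invertible, and the lemma is asserted for $m=0$ in that degree.
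\end{proof}

\begin{lem}[Upper bound for massless quarks]\label{lem:massless}
There is an absolute constant $C_0\geq1$ such that $D_0(E)\le C_0^{\rk E}$ whenever $\deg E=0$.
\end{lem}

\begin{proof}
On a closed surface the Yang--Mills flow exists for all time and converges in $C^\infty$ to a connection $A(\infty)$; see \cite{Rad} and \cite[Theorem 1.1]{Wil}. We may assume $D_0(E)>0$. Then $D_0(A(t))$ increases to $D_0(A(\infty))<\infty$, so $\int_0^\infty\norm{F_{A(t)}}^2dt<\infty$ by Lemma \ref{lem:mono}. Hence $A(\infty)$ is flat. As $\pi_1(\T)$ is abelian, it is a sum of flat line bundles. These form a compact family, on which $D_0$ is bounded.
\end{proof}

\section{Partial determinant estimates}

Lemma \ref{lem:massless} says little when $T$ has small eigenvalues. We now bound the determinant with those eigenvalues removed.

\begin{theorem}[Partial determinant estimate]\label{thm:partial}
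There is $C_1=C_1(N)$ such that $D^{(k)}(A)\le(C_1/k)^k$ for every smooth $A$ and every $k\geq1$.
\end{theorem}

\begin{proof}
\textbf{Step 1.} We show that, with an absolute constant $C$,
\begin{equation}\label{eq:step1}
D^{(k)}(E)\le C^{\rk E+k}\qquad\text{whenever $T_E$ is invertible.}
\end{equation}
Take a holomorphic line bundle of degree one on a double cover of $\T$, with any Hermitian metric. It has $H^1=0$, and $H^0$ is spanned by a section with exactly one zero. Let $W$ be its direct image, which has rank $2$ and degree $1$. Then $T_W$ is onto, and its kernel is spanned by a section $w$ with $\norm w=1$ that vanishes nowhere. Let $V$ be the conjugate bundle of $W$. Then $T_V$ is injective and $\ker T_V^*=\mathbb C\bar w$.

Choose orthonormal eigensections $\psi_1,\dots,\psi_k$ of $\Box^+_E$ for $\lambda_1,\dots,\lambda_k$, and put $\chi_j=\lambda_j^{-1/2}T_E\psi_j$. Writing $(\cdot,\cdot)$ for the pointwise inner product, define $\beta:E\to V^{\oplus k}$ and $\beta':W^{\oplus k}\to E$ by
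\[
\beta\psi=\Big((\psi,\psi_j)\frac{\bar w}{\abs w^2}\Big)_{j=1}^k,\qquad
\beta'(u_1,\dots,u_k)=\sum_{j=1}^k\frac{(u_j,w)}{\abs w^2}\chi_j .
\]
With pointwise Hilbert--Schmidt norms, $\norm\beta^2+\norm{\beta'}^2\le Ck$. On $V^{\oplus k}\oplus E\oplus W^{\oplus k}$, which has degree zero, consider
\[
\mathcal T_t=\begin{pmatrix}T_V&t\beta&0\\0&T_E&t\beta'\\0&0&T_W\end{pmatrix}.
\]
Let $\Pi$ be the orthogonal projection onto $(\ker T_V^*)^{\oplus k}$. Eliminating the invertible blocks leaves the Schur complement $-t^2\mathsf S$, where
\[
\mathsf S=\Pi\beta T_E^{-1}\beta':(\ker T_W)^{\oplus k}\to(\ker T_V^*)^{\oplus k}.
\]
In the orthonormal bases given by $w$ and $\bar w$, we have $\mathsf S=\mathrm{diag}(\lambda_1^{-1/2},\dots,\lambda_k^{-1/2})$.

In detail, let us solve $\mathcal T_t(v,\psi,u)=(f_1,f_2,f_3)$. The last row determines $u$ up to an element $u_0$ of the kernel. The middle row gives $\psi=T_E^{-1}(f_2-t\beta'u)$. The first row has a solution $v$, necessarily unique, exactly when $\Pi(f_1-t\beta\psi)=0$. This condition has the form $t^2\mathsf Su_0=-\Pi f_1+O(t)\norm{(f_2,f_3)}$, with a right side independent of $u_0$. So $\mathcal T_t$ is invertible for $t>0$, and as $t\to0$ the operator $t^2\mathcal T_t^{-1}$ tends in norm to $(f_1,f_2,f_3)\mapsto(0,0,-\mathsf S^{-1}\Pi f_1)$. The $k$ lowest eigenvalues of $\mathcal T_t^*\mathcal T_t$ therefore have product $t^{4k}(\lambda_1\cdots\lambda_k)^{-1}(1+o(1))$. Also $D^{(k)}(\mathcal T_t)\to c^kD_0(E)$, where $c=D^{(0)}(V)D^{(1)}(W)>0$. Hence
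\begin{equation}\label{eq:limit}
\lim_{t\to0}t^{-4k}D_0(\mathcal T_t)=c^kD^{(k)}(E).
\end{equation}

On the other hand, $\dot{\mathcal T}_t=[\mathcal T_t,\theta]$ with $\theta=t^{-1}\mathrm{diag}(-1,0,1)$. The first and last diagonal blocks of $B=\frac12[\mathcal T_t,\mathcal T_t^*]$ are $B_V+\frac{t^2}2\beta\beta^*$ and $B_W-\frac{t^2}2\beta'^*\beta'$. Lemma \ref{lem:var} gives
\[
\frac d{dt}\ln D_0(\mathcal T_t)=\frac{4k}t-\frac t{2\pi}\big(\norm\beta^2+\norm{\beta'}^2\big).
\]
Integrating and using \eqref{eq:limit}, we obtain
\[
D_0(\mathcal T_1)=c^kD^{(k)}(E)\exp\Big(-\frac{\norm\beta^2+\norm{\beta'}^2}{4\pi}\Big).
\]
The left side is at most $C_0^{\rk E+4k}$ by Lemma \ref{lem:massless}. This proves \eqref{eq:step1}.

\textbf{Step 2.} Suppose $T_A$ is invertible. Let $E$ be the direct image of its bundle under the covering $x\mapsto\ell x$ of $\T$. Then $\rk E=\ell^2N$, and the eigenvalues of $\Box^+_E$ are $\lambda_j(A)/\ell^2$. The zeta function of $(\lambda_j)_{j>k}$ equals $-k$ at the origin, so
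\[
\ell^{2k}D^{(k)}(A)=D^{(k)}(E)\le C^{\ell^2N+k}.
\]
Take $\ell=\lceil\sqrt k\rceil$, so that $k\le\ell^2\le4k$. This proves the theorem when $T_A$ is invertible.

In general, $T_{sA}$ is invertible at $s=0$ by antiperiodicity. By the analytic Fredholm theorem it is invertible for all $s$ outside a discrete set. Let $s\to1$ and use the continuity of $D^{(k)}$.
\end{proof}

\begin{lem}[Upper bound for massive quarks]\label{lem:massive}
For each $m\geq0$ there is $C$ such that $D_m(A)\le C(1+\norm{F_A}_\infty)^C$ for every smooth $A$.
\end{lem}

\begin{proof}
Fix $0<\delta<\min(1/C_1,4\pi/N)$. Weyl's law gives $\lambda_j\sim4\pi j/N$, so there is a largest $k$ with $\lambda_k\le\delta k$. We take $k=0$ if no index has this property. For $k\geq1$, Theorem \ref{thm:partial} yields
\[
D^{(k)}\prod_{j\le k}(\lambda_j+m^2)\le\Big(1+\frac{C_1m^2}k\Big)^k\le e^{C_1m^2}.
\]
For $k=0$ the left side is bounded by Lemma \ref{lem:massless}. The difference between $\ln D_m$ and the logarithm of the left side is
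\[
\gamma_Ea_0m^2+\int_0^\infty\Big((1-e^{-sm^2})\Theta_k(s)-a_0m^2\mathbf 1_{s<1}\Big)\frac{ds}s
\le C+m^2\int_0^\infty\Big(\Theta_k(s)-\frac{a_0}s\mathbf 1_{s<1}\Big)ds .
\]
Put $K=1+\norm{F_A}_\infty$. Kato's inequality \cite{HSU} gives $\Tr e^{-s\nabla^*\nabla}\le N\Tr e^{s\Delta}$, and hence $\Theta_k(s)\le e^{sK}(a_0/s+C)$. So the last integrand is at most $CK$ for $s\le1/K$. For $s\geq1/K$, the choice of $k$ gives $\Theta_k(s)\le(e^{\delta s}-1)^{-1}$. The integral is therefore at most $C+\delta^{-1}\ln(1+K/\delta)$.
\end{proof}

\section{The flow with rough initial data}

For $M\geq1$ put $t_M=\eta_0M^{-60}$, where $\eta_0\in(0,1]$ is a small constant. The following lemma is standard; compare \cite{CC,CCHS}.

\begin{lem}[Short time existence]\label{lem:short}
If $\norm A_*\le M$, then \eqref{eq:flow} has a smooth solution $A(s)$, $0<s\le t_M$, with initial value $A$, and
\[
\norm{A(s)}_\infty+s^{1/2}\norm{\partial A(s)}_\infty\le CMs^{-\kappa},\qquad
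\norm{\partial(A(s)-e^{s\Delta}A)}_\infty\le CM^3s^{-2\kappa}.
\]
For each $s>0$, the map $A\mapsto A(s)$ is continuous from $\{\norm A_*\le M\}$ to $C^\infty$. If $A$ is smooth, the solution is smooth up to $s=0$.
\end{lem}

\begin{proof}
Use the norm $\sup_{s\le t_M}s^\kappa(\norm{A(s)}_\infty+s^{1/2}\norm{\partial A(s)}_\infty)$, in which $e^{s\Delta}A$ has size at most $CM$. On the ball of radius $2CM$, the nonlinear terms in \eqref{eq:flow} are $O(M^3s^{-1/2-2\kappa})$ in $L^\infty$. Their Duhamel integral is $O(M^3s^{1/2-2\kappa})$, with gradient $O(M^3s^{-2\kappa})$. Differences obey the same bounds, with one factor $M$ replaced by the norm of the difference. Since $M^3t_M^{1/2-\kappa}$ is small, the Duhamel map is a contraction, and its fixed point is Lipschitz in $A$. The other statements follow from parabolic regularity.
\end{proof}

\begin{lem}[Representation formula]\label{lem:formula}
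The function $D_m$ extends uniquely to bounded connections so that it is continuous under uniformly bounded $L^2$ convergence. The extension is invariant under Lipschitz gauge transformations. If $A$ is bounded, $\norm A_*\le M$ and $0<t\le t_M$, then
\begin{equation}\label{eq:formula}
D_m(A)=D_m(A(t))\exp\Big(-\frac{\norm{PA}^2-\norm{P_tA}^2}{2\pi}+\mathcal R_t(A)\Big).
\end{equation}
Here $\mathcal R_t$ is continuous on $\{\norm A_*\le M\}$ and $\abs{\mathcal R_t(A)}\le CM^8t^{3/20}\le C$.
\end{lem}

\begin{proof}
Define
\[
\mathcal R_t(A)=\int_0^t\Big(\frac1\pi\norm{de^{s\Delta}A}^2-\frac1\pi\norm{F_{A(s)}}^2+K_m(A(s))\Big)ds .
\]
Since $2\int_0^t\norm{de^{s\Delta}A}^2ds=\norm{PA}^2-\norm{P_tA}^2$, Lemma \ref{lem:mono} gives \eqref{eq:formula} for smooth $A$.

By Lemma \ref{lem:short}, both $F_{A(s)}$ and $de^{s\Delta}A$ are $O(M^2s^{-1/2-\kappa})$ in $L^\infty$, and their difference is $O(M^3s^{-2\kappa})$. So the first two terms of the integrand add up to $O(M^5s^{-1/2-3\kappa})$.

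To estimate $K_m$ for $m>0$, let $J=(1-\Delta)^{1/2}$ and let $a$ be a smooth connection. We have $\norm{J\psi}\le\norm{T_a\psi}+C(1+\norm a_\infty)\norm\psi$, and likewise with $T_a^*$. Hence $\norm{J(R^\pm)^{1/2}}_{\mathrm{op}}\le C(1+\norm a_\infty)$, and
\[
K_m(a)=4m^2\norm{(R^+)^{1/2}B(R^-)^{1/2}}^2_{\mathrm{HS}}\le C(1+\norm a_\infty)^4\norm{J^{-1}BJ^{-1}}_{\mathrm{HS}}^2 .
\]
The Fourier sum $\sum_\xi(1+\abs\xi^2)^{-1}(1+\abs{\xi+\xi'}^2)^{-1}$ is at most $C(1+\abs{\xi'})^{-1}$. Thus
\[
\norm{J^{-1}BJ^{-1}}_{\mathrm{HS}}^2\le C\norm B_{H^{-1}}\norm B\le C(1+\norm a_\infty)^2\norm{F_a}_\infty .
\]
It follows that $K_m(A(s))\le CM^8s^{-1/2-7\kappa}=CM^8s^{-17/20}$. This proves the bound on $\mathcal R_t$. Its continuity follows by dominated convergence.

By \eqref{eq:interp}, the right side of \eqref{eq:formula} is continuous under uniformly bounded $L^2$ convergence. Smooth connections are dense in this sense, so it defines the extension. A Lipschitz map $\T\to G$ is a limit in $H^1$ of smooth maps with bounded Lipschitz constants, which gives gauge invariance.
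\end{proof}

\section{Gauge fixing}

Let $Q=[0,1]^2$ and $\alpha=x\,dy$. For a form on $Q$, a subscript $p$ denotes its pullback to the plaquette $p$ by translation and dilation, extended by zero. This operation preserves $L^2$ norms of one-forms.

Let $U$ be a field on $\Lambda_n$ and put $\Phi_p=\log U_{\partial p}$. We say that $A$ \emph{interpolates} $U$ if two conditions hold:
\begin{enumerate}
\item[(i)] on each closed plaquette, $A=g_p\cdot(\Phi_p\alpha_p)$ with $g_p$ Lipschitz and $g_p(x_p)=1$;
\item[(ii)] on each edge $e$, the connections induced from the two sides agree and have holonomy $U_e$.
\end{enumerate}

\begin{lem}[Interpolation]\label{lem:interp}
Suppose the logarithms $\Phi_p$ are unique. Then $U$ has an interpolation, and interpolations of gauge equivalent fields differ by a Lipschitz gauge transformation.
\end{lem}

\begin{proof}
Put the constant connection $\epsilon_n^{-1}\log U_e$ on each edge, and fill the plaquettes by Lemma \ref{lem:fill}.

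Suppose $(g_p)$ and $(g_p')$ give two interpolations of $U$. Then $g_p'g_p^{-1}$ equals $1$ at $x_p$, and hence at every corner of $p$, because the link variables agree. On an edge it is thus the unique transformation that starts at $1$ and carries the first edge connection to the second. So these maps glue together. Finally, a gauge transformation $h$ at the vertices extends to a Lipschitz map $\T\to G$, and $h\cdot A$ interpolates $h\cdot U$.
\end{proof}

Number the quarters $Q_1,\dots,Q_4$ of $Q$ in the order lower right, lower left, upper right, upper left. Let $\ell_i$ be the loop that goes from $0$ up and then right to the lower left corner of $Q_i$, runs around $Q_i$ counterclockwise, and returns the same way. These loops freely generate the fundamental group of the $2\times2$ grid, and $\ell_1\ell_2\ell_3\ell_4=\partial Q$. For a plaquette $p$ of $\Lambda_n$, let $Y_p=(Y_{p,1},\dots,Y_{p,4})$ be the holonomies of $U^{n+1}$ along the corresponding loops, and put $\xi_{p,i}=\log Y_{p,i}$.

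Lemma \ref{lem:refine} provides bounded real one-forms $\omega_1,\dots,\omega_4$, supported in $Q$, such that
\begin{equation}\label{eq:omega}
\sum_{i=1}^4\omega_i=0,\qquad d\omega_i=(4\cdot\mathbf 1_{Q_i}-\mathbf 1_Q)\,dx\wedge dy\quad\text{on }\mathbb R^2 .
\end{equation}

\begin{lem}[Multiscale gauge]\label{lem:gauge}
There are lattice gauge transformations $h_n$ and interpolations $A^n$ of $h_n\cdot U^n$, both measurable functions of $U^n$, with the following properties. First, $\norm{A^0}_\infty\le C\max_e\abs{\log U^0_e}$. Second, put
\[
a_n=A^{n+1}-A^n,\qquad b_p=\sum_{i=1}^4\big(\Ad_{h_n(x_p)}\xi_{p,i}\big)\,\omega_{i,p},\qquad
\rho_n=1+\norm{A^n}_\infty+\epsilon_n^{-1}\max_{p,i}\abs{\xi_{p,i}},
\]
where $p$ runs over the plaquettes of $\Lambda_n$. Then
\begin{equation}\label{eq:gauge}
\norm{a_n}_\infty\le C\epsilon_n^{-1}\max_{p,i}\abs{\xi_{p,i}},\qquad
\Big\lVert a_n-\sum_pb_p\Big\rVert_\infty\le C\epsilon_n\rho_n^2 .
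\end{equation}
\end{lem}

\begin{proof}
Take $h_0=1$, and take $A^0$ from the proof of Lemma \ref{lem:interp}. Suppose $A^n$ has been constructed. On $p$ it has the form $g_p\cdot(\Phi_p\alpha_p)$, with $\Phi_p=\log U^n_{\partial p}$ and $g_p(x_p)=h_n(x_p)$. With $\mathcal B$ as in Lemma \ref{lem:refine}, define
\[
A^{n+1}=g_p\cdot\mathcal B(Y_p)_p\qquad\text{on }p .
\]
This induces the same connection on $\partial p$ as $A^n$ does, so the pieces match. Its holonomies along the edges of $\Lambda_n$ are $h_n\cdot U^n$. Along the four loops in $p$ they are $h_n(x_p)Y_{p,i}h_n(x_p)^{-1}$. Up to backtracking, every path in $\Lambda_{n+1}$ between vertices of $\Lambda_n$ is a product of such edges and loops. Hence $A^{n+1}$ interpolates $h_{n+1}\cdot U^{n+1}$ for a unique extension $h_{n+1}$ of $h_n$.

On $p$ we have $a_n=\Ad_{g_p}(\mathcal B(Y_p)-\Phi_p\alpha)_p$. Also $\abs{dg_p}\le C(\abs{A^n}+\epsilon_n^{-1}\abs{\Phi_p})\le C\rho_n$, so $g_p$ stays within $C\epsilon_n\rho_n$ of $h_n(x_p)$. Now \eqref{eq:gauge} follows from \eqref{eq:refine}.
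\end{proof}

\section{Decay estimates}

We now estimate the increments $a_n$. To prove later that $Z>0$, we also need the estimates conditionally on the events
\[
\Omega_k=\big\{\norm{A^k}_\infty\le\epsilon_k,\ \abs{\log U^k_{\partial p}}\le\epsilon_k\text{ for all }p\big\},\qquad k\geq1 .
\]
The event $\Omega_k$ depends only on $U^k$. By Lemma \ref{lem:gauge} it holds when all links of $U^k$ are close to $1$, so $\mu(\Omega_k)>0$. Put $\mathbb P_0=\mu$ and $\mathbb P_k=\mu(\,\cdot\mid\Omega_k)$. We write $\mom{\cdot}$ for the norm of $L^q(\mathbb P_k)$.

Let $\Pi_n$ be the orthogonal projection onto functions that are constant on the plaquettes of $\Lambda_n$. With $(-\Delta)^{-1}=0$ on constants, define for $t\geq0$
\[
\Gamma_n(t)=\Tr\big(\Pi_ne^{2t\Delta}(-\Delta)^{-1}\big),\qquad X_n(t)=\norm{P_tA^n}^2-\tau\dim G\cdot\Gamma_n(t).
\]

\begin{theorem}\label{thm:decay}
For each $q\geq2$ there is $C_q$ such that, for all $n\geq k\geq0$ and $t\geq0$,
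\[
\mom{\norm{a_n}_*}\le C_q2^{-n/50},\qquad\mom{X_{n+1}(t)-X_n(t)}\le C_q2^{-(n-k)/2}.
\]
\end{theorem}

\begin{proof}
Write $\epsilon=\epsilon_n$ and $b=\sum_pb_p$. No constant below depends on $k$, $n$ or $t$.

\textbf{Step 1. Conditional laws.} In each plaquette $p$, replace three of the four interior links by three of the $Y_{p,i}$ as integration variables in $\mu_{n+1}$. This preserves Haar measure. It shows that, given $U^n$, the quadruples $Y_p$ are independent. Each has the law of four independent $H_{\tau_{n+1}}$ variables conditioned on the product $u=U^n_{\partial p}$. Since $H_t$ is a class function, $Y_{p,i}$ has the conditional density
\begin{equation}\label{eq:bridge}
H_{\tau_n/4}(y)\,H_{3\tau_n/4}(y^{-1}u)\,/\,H_{\tau_n}(u),
\end{equation}
which does not depend on $i$. Because $\sum_i\omega_i=0$, the $b_p$ are therefore conditionally independent and \emph{centered} given $U^n$.

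Call a plaquette of $\Lambda_{k+1}$ a block. Under $\mathbb P_k$, the conjugacy class of the holonomy around a block has density at most $C$ with respect to its law under $H_{\tau_{k+1}}$. For $k=0$ this is clear from the formula for $\mu_1$. For $k\geq1$ it follows from \eqref{eq:bridge} and the heat kernel bounds
\[
\sup H_{3\tau_k/4}\le C\tau_k^{-\dim G/2}\le C'H_{\tau_k}(u),\qquad\abs{\log u}\le\epsilon_k .
\]
Suppose that the class of a block had exactly the law $H_{\tau_{k+1}}$. By induction on $n>k$, the quadruples $Y_p$ in that block, each taken up to simultaneous conjugation, would then be distributed as if all $Y_{p,i}$ were independent with law $H_{\tau_{n+1}}$. We call this the free law. Thus, within one block, the true law of these classes has density at most $C$ with respect to the free law.

By the Gaussian upper bound and the small time expansion of $H_t$,
\begin{equation}\label{eq:moments}
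\int_G\abs{\log y}^qH_t(y)\,dy\le C_qt^{q/2},\qquad\int_G\abs{\log y}^2H_t(y)\,dy=t\dim G+O(t^{3/2}).
\end{equation}
Hence $\mom{\xi_{p,i}}\le C_q\epsilon$ for $n\geq k$. Bound the maximum of the $4^{n+1}$ variables $\abs{\xi_{p,i}}$ by a high moment, and use $\norm{A^k}_\infty\le C$ and \eqref{eq:gauge}. This gives
\begin{equation}\label{eq:rho}
\mom{\rho_n}\le C_{q,\eta}2^{\eta n}\qquad\text{for every }\eta>0 .
\end{equation}

\textbf{Step 2. Linear terms.} The form $b_p$ is supported in $p$, and $\norm{b_p}\le C\epsilon\rho_n$. Let $I$ be a set of plaquettes, and let $\phi\in L^2$ depend only on $U^n$ and on the $Y_p$ with $p\notin I$. Burkholder's inequality gives
\begin{equation}\label{eq:burk}
\mom{\sum_{p\in I}\langle\phi,b_p\rangle}\le C_q\mom{\Big(\sum_{p\in I}\abs{\langle\phi,b_p\rangle}^2\Big)^{1/2}}\le C_q\epsilon\mom{\rho_n\norm\phi}.
\end{equation}
Apply this to each Fourier coefficient of $b$. Since $\sum_{\xi\in\mathbb Z^2}(1+\abs\xi^2)^{-2}<\infty$, Minkowski's inequality and \eqref{eq:gauge} give $\mom{\norm{a_n}_{H^{-2}}}\le C_q\epsilon\mom{\rho_n^2}$. The first assertion now follows from \eqref{eq:interp}, \eqref{eq:rho} and H\"older's inequality.

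\textbf{Step 3. Quadratic terms.} Order the plaquettes and put $d_p=\sum_{p'<p}\langle P_t^2b_p,b_{p'}\rangle$. By \eqref{eq:gauge},
\[
\norm{P_tA^{n+1}}^2-\norm{P_tA^n}^2=2\langle P_t^2A^n,b\rangle+2\sum_pd_p+\sum_p\norm{P_tb_p}^2+O(\epsilon\rho_n^3).
\]
By \eqref{eq:burk}, the first term has norm at most $C_q\epsilon\mom{\rho_n^2}$, and $\mom{d_p}\le C_q\epsilon^2\mom{\rho_n^2}$. The $\epsilon^{-2}$ variables $d_p$ are martingale differences, so their sum also has norm at most $C_q\epsilon\mom{\rho_n^2}$. By \eqref{eq:rho}, all terms except the third are $O(2^{-n/2})$ in $L^q$.

For the third term, note that
\[
\norm{P_tb_p}^2=\sum_{i,j}(\xi_{p,i},\xi_{p,j})\,\langle P_t\omega_{i,p},P_t\omega_{j,p}\rangle
\]
depends only on the conjugacy class of $Y_p$, and is $O(\epsilon^2)$ in $L^q$. Under the free law these variables are independent, and each $\xi_{p,i}$ is centered because $H_t(y)=H_t(y^{-1})$. So the free means add up to
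\[
\gamma_n(t)=v_n\sum_{p,i}\norm{P_t\omega_{i,p}}^2,\qquad v_n=\int_G\abs{\log y}^2H_{\tau_{n+1}}(y)\,dy .
\]
For $n>k$, a block contains $4^{n-k-1}$ plaquettes. Its centered sum is therefore $O(2^{n-k}\epsilon^2)$ in $L^q$ for the free law, and hence also for $\mathbb P_k$. Adding the $4^{k+1}$ blocks gives
\[
\mom{\sum_p\norm{P_tb_p}^2-\gamma_n(t)}\le C_q2^{k-n}.
\]
For $n=k$ this bound follows directly from the triangle inequality.

It remains to identify $\gamma_n(t)$. Let $e_{p,i}$ be the $L^2$-normalized indicator function of the $i$th quarter of $p$. By \eqref{eq:omega}, $(\Pi_{n+1}-\Pi_n)e_{p,i}=\frac\epsilon2*d\omega_{i,p}$, where $*$ is the Hodge star. Since $\norm{P_t\omega}^2=\langle d\omega,e^{2t\Delta}(-\Delta)^{-1}d\omega\rangle$, we obtain
\[
\Gamma_{n+1}(t)-\Gamma_n(t)=\frac{\epsilon^2}4\sum_{p,i}\norm{P_t\omega_{i,p}}^2\in[0,C].
\]
By \eqref{eq:moments}, $\gamma_n(t)=\tau\dim G\,(\Gamma_{n+1}(t)-\Gamma_n(t))+O(\epsilon)$. This proves the second assertion.
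\end{proof}

\section{Convergence of the determinants}

The number $\Gamma_n(0)$ is the average of the Green function of $\T$ over $p\times p$, where $p$ is a plaquette of $\Lambda_n$. Hence
\begin{equation}\label{eq:cn}
c_n:=\frac{\tau\dim G}{2\pi}\Gamma_n(0)=\sigma\ln\epsilon_n^{-1}+\mathrm{const}+o(1),
\end{equation}
and $c_n$ is nondecreasing. Write $X_n=X_n(0)=\norm{PA^n}^2-2\pi c_n$. If $\norm{A^n}_*\le M$ and $0<t\le t_M$, then \eqref{eq:formula} becomes
\begin{equation}\label{eq:master}
e^{c_n}D_m(U^n)=D_m(A^n(t))\exp\Big(\frac{\Xi_n}{2\pi}+\mathcal R_t(A^n)\Big),\qquad\Xi_n=\norm{P_tA^n}^2-X_n .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:det}]
Define the random variable
\[
M=2+\norm{A^0}_*+\sum_{n\geq0}2^{n/100}\big(\norm{a_n}_*+\abs{X_{n+1}-X_n}\big).
\]
By Theorem \ref{thm:decay} with $k=0$, all moments of $M$ are finite. We have $\norm{A^n}_*\le M$ and
\begin{equation}\label{eq:cauchy}
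\norm{A^n-A^j}_*+\abs{X_n-X_j}\le M2^{-j/100},\qquad n\geq j .
\end{equation}
So almost surely $X_n$ converges, and $A^n$ converges in $\norm\cdot_*$ to a distribution $A$.

Apply \eqref{eq:master} to each sample, with $t=t_M$. By Lemmas \ref{lem:short} and \ref{lem:formula}, every term on the right converges. The limit is positive if $m>0$, because then $D_m(A(t))>0$. Together with \eqref{eq:cn}, this proves the almost sure statements.

Next we bound the right side of \eqref{eq:master}. Lemmas \ref{lem:massive} and \ref{lem:short} give $D_m(A^n(t))\le CM^C$, and $\abs{\mathcal R_t}\le C$. Since $\norm{P_tA^n}\le\norm{PA^n}$, we have $\Xi_n\le2\pi c_n$ for all $n$. By \eqref{eq:cauchy},
\[
\Xi_n\le\Xi_j+CM^2t^{-2\kappa}2^{-j/100},\qquad n\geq j .
\]
Choose $j\le C\ln M$ so that the last term is at most $1$. Considering $n\le j$ and $n\geq j$ separately, we get $\Xi_n\le2\pi c_j+1\le C\ln M$ for every $n$. Therefore
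\[
\sup_ne^{c_n}D_m(U^n)\le CM^C .
\]
Convergence in $L^q$ follows by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
We keep $A$ and $M$ from the last proof. By Theorem \ref{thm:decay}, $X_n(t)$ converges in $L^q$ to a limit $X(t)$, uniformly in $t\geq0$. For fixed $n$ we have $X_n(t)\to X_n(0)$ as $t\to0$. Hence $X(t)\to X(0)$ in probability. For $t>0$,
\[
\norm{P_tA}^2-X(t)=\tau\dim G\cdot\Tr\big(e^{2t\Delta}(-\Delta)^{-1}\big)=\pi\sigma\ln t^{-1}+\mathrm{const}+o(1).
\]
Let $n\to\infty$ in \eqref{eq:master}. On the event $\{t\le t_M\}$, whose probability tends to one, we obtain
\[
\lim_{n\to\infty}e^{c_n}D_m(U^n)=t^{-\sigma/2}D_m(A(t))\exp\Big(\frac{X(t)-X(0)}{2\pi}+\mathcal R_t(A)+\mathrm{const}+o(1)\Big).
\]
Since $\mathcal R_t(A)\to0$, the theorem follows.
\end{proof}

\section{Convergence of the measures}

We first show that the limit is nontrivial.

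\begin{lem}[Lower bound]\label{lem:lower}
The product $\prod_{j=1}^f\mathcal D_{m_j}$ is not essentially bounded.
\end{lem}

\begin{proof}
By Theorem \ref{thm:decay} and Markov's inequality, there is $C$ independent of $k$ such that, with $\mathbb P_k$-probability at least $1/2$,
\[
\norm{A^n}_*\le C2^{-k/50}\quad\text{and}\quad X_n\le X_k+C\le C+1-2\pi c_k\qquad\text{for all }n\geq k .
\]
On this event, and for large $k$, use \eqref{eq:master} with $M=1$ and $t=t_1$. The map $a\mapsto D_m(a(t_1))$ is continuous at $a=0$. Its value there is $D_m(0)$, which is positive even for $m=0$, by antiperiodicity. Thus $e^{c_n}D_{m_j}(U^n)\geq C^{-1}e^{c_k}$ for all $j$ and all $n\geq k$. The event has positive $\mu$-measure, and $c_k\to\infty$.
\end{proof}

\begin{lem}[Quark loops]\label{lem:loops}
For every quark loop $L$, the sequence $L(A^n)$ converges almost surely and in every $L^q(\mu)$, $q<\infty$.
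\end{lem}

\begin{proof}
Let $M$ be as in the proof of Theorem \ref{thm:det}, and let $S_n=(\slashed D_{A^n}+m)^{-1}$ with $m>0$. We use the product estimate $\norm{a\psi}_{H^{-1/4}}\le C\norm a_*\norm\psi_{H^{1/4}}$, which follows from Bony's decomposition \cite[Chapter 2]{BCD}. It gives
\[
\norm\psi_{H^{3/4}}\le C\norm{\slashed D_0\psi}_{H^{-1/4}}\le C\norm{\slashed D_{A^n}\psi}+CM\norm\psi_{H^{3/4}}^{1/3}\norm\psi^{2/3}.
\]
Since $\slashed D_{A^n}$ is skew-adjoint, both $S_n$ and $S_n^*$ therefore map $L^2$ to $H^{3/4}$ with norm at most $CM^{3/2}$. Hence $S_n$ is bounded by $CM^{3/2}$ in each Schatten class of exponent greater than $8/3$. The resolvent identity and the product estimate give $\norm{S_n-S_j}_{\mathrm{op}}\le CM^3\norm{A^n-A^j}_*$. By interpolation, $S_n$ converges in the Schatten class of exponent $3$.

For $r\geq3$ in \eqref{eq:loop}, H\"older's inequality now shows that $L(A^n)$ converges and that $\abs{L(A^n)}\le CM^C$. For $r=2$, choose a smooth function $\chi$ equal to $1$ on the support of $\phi_1$ and to $0$ on the support of $\phi_2$. Then
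\[
\phi_1S_n\phi_2=\phi_1[\chi,S_n]\phi_2=\phi_1S_n[\slashed D_0,\chi]S_n\phi_2 ,
\]
which reduces this case to $r=3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:det}, $\prod_j\epsilon_n^{-\sigma}D_{m_j}(U^n)$ converges to $\prod_j\mathcal D_{m_j}$ in every $L^q(\mu)$, $q<\infty$. By Lemma \ref{lem:lower}, this nonnegative limit has positive integral and is not constant. So the densities of $\nu_n$ converge to that of $\nu$ in every $L^q(\mu)$, and $\nu\neq\mu$. Wilson loops are bounded, and quark loops are covered by Lemma \ref{lem:loops}. The last assertion follows from H\"older's inequality.
\end{proof}

\appendix
\section{Filling a square}

\begin{lem}\label{lem:fill}
Let $\eta$ be a connection on $\partial Q$ that is constant on each side, with $\norm\eta_\infty\le\operatorname{diam}G$. Let $\Psi$ be the logarithm of its holonomy. There is a Lipschitz map $g:Q\to G$ with $g(0)=1$, depending measurably on $\eta$, such that $\mathcal E(\eta)=g\cdot(\Psi\alpha)$ induces $\eta$ on $\partial Q$ and $\norm{\mathcal E(\eta)}_\infty\le C\norm\eta_\infty$. Near $\eta=0$, the map $\mathcal E$ is analytic with values in $L^\infty$.
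\end{lem}

\begin{proof}
Let $y(x)$ and $y'(x)$ be the holonomies of $\eta$ and of $\Psi\alpha$ along $\partial Q$ from $0$ to $x$. The total holonomies agree, so $g=y^{-1}y'$ is a Lipschitz loop. It carries $\Psi\alpha$ to $\eta$ on $\partial Q$.

Suppose first that $g$ is uniformly close to $1$. At the center of $Q$, give $\log g$ the mean of its four corner values, and extend it affinely along rays. This is a bounded linear extension operator on Lipschitz functions, and it reproduces affine functions. Lipschitz functions form a Banach algebra, so $\mathcal E$ is analytic near $0$, with $\mathcal E(0)=0$.

In general the loops $g$ are uniformly Lipschitz. By the Arzel\`a--Ascoli theorem, each is uniformly close to a member of a finite list $g_1=1,g_2,\dots$ of Lipschitz loops. Take the first such member $g_j$. It extends to a Lipschitz map on $Q$ because $G$ is simply connected, and $g_j^{-1}g$ extends by the rule above. This bounds $\mathcal E(\eta)$ uniformly, which suffices away from $\eta=0$.
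\end{proof}

\begin{lem}\label{lem:refine}
There are bounded real one-forms $\omega_i$ satisfying \eqref{eq:omega} with the following property. For $Y\in G^4$ put $\xi_i=\log Y_i$ and $\Phi=\log(Y_1Y_2Y_3Y_4)$. There is a connection $\mathcal B(Y)$ on $Q$, measurable in $Y$, which interpolates a field on the $2\times2$ grid, has holonomy $Y_i$ along $\ell_i$, induces the same connection on $\partial Q$ as $\Phi\alpha$, and satisfies
\begin{equation}\label{eq:refine}
\Big\lVert\mathcal B(Y)-\Phi\alpha-\sum_i\xi_i\omega_i\Big\rVert_\infty\le C\max_i\abs{\xi_i}^2 .
\end{equation}
\end{lem}

\begin{proof}
Orient the edges upward and to the right. On $\partial Q$ use $\Phi\alpha$. The two links on the right side are then $e^{\Phi/2}$, and the other boundary links are $1$. Give the lower and upper interior vertical edges the links $Y_2$ and $Y_4$. Give the left and right interior horizontal edges the links $1$ and $(Y_1Y_2)^{-1}e^{\Phi/2}$. The holonomy along $\ell_i$ is then $Y_i$. Put on each interior edge the constant connection given by the logarithm of its link, and fill the four quarters by Lemma \ref{lem:fill}. This defines $\mathcal B(Y)$. It is uniformly bounded, and it is analytic in $\xi$ near $0$, where it vanishes.

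To first order in $\xi$, all products in $G$ become sums. So the linear part of $\mathcal B(Y)-\Phi\alpha$ is $\sum_i\xi_i\omega_i$ with real one-forms $\omega_i$. This gives \eqref{eq:refine} for small $\xi$, and the uniform bound gives it for the other $\xi$.

On $Q_j$, the linear part of $\mathcal B(Y)$ is $\xi_j\alpha_{Q_j}$ plus the differential of a Lipschitz function. The tangential components of $\omega_i$ match across the interior edges and vanish on $\partial Q$. This proves the formula for $d\omega_i$.

Finally, suppose all $\xi_i$ equal the same small $\xi$. Then $\Phi=4\xi$, and all the edge connections are restrictions of $\Phi\alpha$. On the boundary of each quarter, $\log g$ is the restriction of an affine function, which the extension rule reproduces. So $\mathcal B(Y)=\Phi\alpha$, and hence $\sum_i\omega_i=0$.
\end{proof}

\end{document}
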